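\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{TA}{\sc theorem A}
\newtheorem*{TB}{\sc theorem B}
\newtheorem{thm}{\sc theorem}[section]
\newtheorem{pro}[thm]{\sc proposition}
\newtheorem{lem}[thm]{\sc lemma}
\newtheorem{cor}[thm]{\sc corollary}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\S{{\bf S}}
\def\D{{\bf D}}
\def\T{{\bf T}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\PP{{\mathcal P}}
\def\SS{{\mathcal S}}
\def\e{\varepsilon}
\def\wt{\widetilde}

\begin{document}

\title[Minimal foliations with aspherical leaves]{Minimal foliations of codimension one with aspherical leaves.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every co-oriented foliation of codimension one on a closed connected $4$-manifold is homotopic, as a hyperplane field and as a Haefliger structure, to a smooth foliation whose leaves are all dense and aspherical. The $5$-sphere also has a foliation with dense aspherical leaves, and so does some simply connected closed manifold in each higher dimension. Thus Novikov's theorem does not extend beyond dimension three, even if the leaves are required to be aspherical, as noncompact surfaces are.
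\end{abstract}
\maketitle

\section{Introduction}

In this paper, foliations are smooth ($C^\infty$), co-oriented and of codimension one, and closed manifolds are connected.

By Novikov's theorem \cite{Nov}, a closed $3$-manifold carrying a foliation without compact leaf is aspherical. It was long asked whether something similar holds in higher dimensions, for instance whether every foliation of an odd sphere has a compact leaf \cite{Law}. Meigniez answered negatively by refining Thurston's h-principle. Following him, we call \emph{formal foliation} a pair made of a $\Gamma_1$-structure and a hyperplane field, which may be homotoped separately. A foliation is \emph{minimal} if its leaves are all dense.

\begin{thm}[Thurston \cite{Th76}, Meigniez \cite{Mei}]\label{TM}
Each homotopy class of formal foliations on a closed manifold contains a foliation. In dimensions $4$ and more, it contains a minimal one.
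\end{thm}

This leaves room for a higher-dimensional Novikov theorem. In dimension $3$, the absence of compact leaves has a second consequence, which is not automatic in higher dimensions: the leaves are aspherical. Novikov uses it to pass from the absence of vanishing cycles to the asphericity of the manifold. Meigniez's construction, on the contrary, introduces spheres into the leaves from its first step, where $1$-handles are added to all of them.

Moreover, several hypotheses a little stronger than asphericity do give rigidity. A closed $4$-manifold foliated by copies of $\R^3$ is a torus \cite{JM,ER}. If the leaves are nonpositively curved for some ambient metric, the manifold is aspherical \cite{St}. (For other approaches to Novikov's theorem in high dimensions, see \cite{Sch} on vanishing hypersurfaces, and \cite{Ven,GNT} on symplectic leaves.) So, one asks whether a closed manifold foliated by noncompact aspherical leaves must be aspherical, or at least must have an infinite fundamental group.

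Both answers are negative. In dimension $4$, asphericity of the leaves puts no constraint at all, either on the manifold or on the homotopy class.

\begin{TA}
On every closed $4$-manifold, every formal foliation is homotopic to a minimal foliation all of whose leaves are aspherical.
\end{TA}

This applies to every closed $4$-manifold of zero Euler characteristic, for example $\S^1\times\S^3$. Simply connected examples begin in dimension $5$.

\begin{TB}
Let $B$ be a closed $4$-manifold having a Morse function without critical points of odd index. For every $k\ge1$, the total space of every principal $\T^k$-bundle over $B$ carries a minimal foliation all of whose leaves are aspherical.
\end{TB}

\begin{cor}
The manifolds $\S^5$, $\S^2\times\S^3$ and $\S^3\times\S^3$ have foliations whose leaves are all dense and aspherical. So has some simply connected closed manifold of each dimension $n\ge5$.
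\end{cor}

For the first sentence, take $B=\C P^2$ or $\S^2\times\S^2$. For the second, take the connected sum of $n-4$ copies of $\C P^2$, and a bundle whose Chern classes form a basis of $H^2(B;\Z)$.

We fall short of an h-principle in dimensions $5$ and more. We do not know whether $\S^7$ has a minimal foliation with aspherical leaves.

\medbreak
Here is the idea of the proof. One weaves into the leaves of a given foliation a \emph{chain mail} of small linked circles, tight enough to leave no room for an essential sphere. The solid torus around each circle is replaced by the product of a circle with a surface of genus one. This makes the leaves aspherical. Each circle exists only over a short transverse interval, and its handle is created at one end of the interval and cancelled at the other, so the ambient manifold does not change.

The creations and cancellations would be singularities of the foliation, unless there is holonomy along the circle at those moments. This holonomy is supplied by a neighboring circle, linked with the first, whose own handle is able to absorb it. Thus each circle of the mail relies on others. On a closed manifold none has to be the first.

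Two local ingredients are borrowed. Linked circles, each carrying the monodromy of the other, appear in Thurston's filling of holes \cite{Th76}. The pullback of a spiral foliation by a Morse function times a circle is Meigniez's way of filling a hole without compact leaf \cite{Mei}. What is new is to assemble them into a self-supporting network, with no closed transversal or ``worm gallery'', and to control the topology of every resulting leaf.

Section \ref{making} produces the foliation in dimension $4$. Section \ref{classes} verifies its homotopy classes. Section \ref{higher} proves theorem B.

\subsection{Conventions and vocabulary.}\label{conv}
We write $\S^1=\R/\Z$, and $P$ for the compact orientable surface of genus one with one boundary circle.

A connected manifold is \emph{good} if it is aspherical and if each of its boundary components is aspherical and $\pi_1$-injective. A manifold is good if and only if some (equivalently, every) connected covering of it is good. Torus bundles over good manifolds are good. A connected manifold obtained by gluing good manifolds along boundary components is good, since it is a graph of aspherical spaces with injective edge maps \cite{SW}.

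Given a foliation and a positively transverse vector field, a \emph{box} is an embedded product $K\times I$, where $I$ is a compact interval, each $K\times t$ lies in a leaf, and each $x\times I$ is a positively oriented segment of orbit. We call $t$ the \emph{level}.

A \emph{pulse} at an interior point $c$ of a compact interval $J$ is a vector field $\xi$, supported in the interior of $J$, such that $\xi(c)\neq0$ and such that $\exp\xi$ is a commutator of two diffeomorphisms supported in the interior of $J$. Pulses exist with either sign of $\xi(c)$: take $\xi_0-\beta_*\xi_0$, where $\beta$ displaces the support of $\xi_0$.

For a closed $1$-form $\lambda$ on $K$, the equation $dt=\xi(t)\lambda$ defines a foliation of $K\times J$. Adding $dg$ to $\lambda$ changes this foliation by the diffeomorphism
\begin{equation}\label{gauge}
(x,t)\longmapsto\bigl(x,\exp(g(x)\xi)(t)\bigr).
\end{equation}
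If $K=\S^1$ and $\lambda$ is a nonzero multiple of $d\theta$, every leaf lying over a component $O$ of $\{\xi\ne0\}$ is a spiral which projects diffeomorphically onto $O$.

Let $c_1<c_2$ be interior to an interval $\hat I$. A \emph{handle function} with values $c_1,c_2$ is a Morse function $f:\D^2\times\hat I\to\hat I$ obtained from the projection by creating, away from the boundary, a cancelling pair of critical points of indices $1,2$ and of values $c_1,c_2$. Its levels are copies of $P$ between these values, and disks outside.

\section{Making the leaves dense and aspherical.}\label{making}

Let $\F$ be any foliation of a closed $4$-manifold $M$. In three steps, we change it into a minimal foliation $\G$ with aspherical leaves.

Fix a positively transverse vector field $V$ and a Riemannian metric. Distances and balls are taken \emph{in the leaves}. Choose $\e>0$ so small that every closed ball of radius $100\e$ lies in the interior of some box $\D^3\times I$.

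\subsection{First step: weaving the chain mail.}\label{mail}
By compactness, there are finitely many disjoint compact segments of orbits, the \emph{posts}, such that:
\begin{enumerate}
\item[(a)] Every open ball of radius $\e$ meets the interiors of at least three posts.
\end{enumerate}
We take them so short that none meets a ball of radius $50\e$ twice. Since a leaf meets a transversal in a countable set, we can put all their ends on distinct leaves. Fix disjoint slight prolongations of the posts.

Let $x,y$ be points of two distinct posts, at distance at most $4\e$. One of them, say $x$, is interior to its post. Join them by an arc of length less than $5\e$ and extend this arc to a thin box $[0,1]\times I$, called a \emph{strip}, in which it is an interior level. If the strip is thin enough, all its levels are shorter than $5\e$, its side through $x$ is interior to the post of $x$, and its other side lies on the prolonged post of $y$. The set of the pairs $(x,y)$ is compact. So, we get finitely many strips such that:
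\begin{enumerate}
\item[(b)] Any two points of distinct posts at distance at most $4\e$ are the ends of an interior level of some strip. Every strip has a side contained in the interior of a post.
\end{enumerate}

In the local orbit spaces of $V$, which have dimension $3$, the posts are points and the strips are arcs. By general position, the strips meet each other and the prolonged posts only along their sides, and they reach the posts from distinct directions. We also arrange that the extreme levels of all posts and strips lie on pairwise distinct leaves.

Now thicken this picture in the local orbit spaces. Replace each point by a tiny disk. Replace each arc by a narrow disk which meets each of the two tiny disks at its ends in a clasp: the boundary of either disk crosses the other disk exactly once. There are no other intersections. We obtain finitely many boxes $\Delta\times I$, where each disk $\Delta$ has diameter less than $6\e$.

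The annuli $\partial\Delta\times I$ are the \emph{rings}, and $I$ is the \emph{lifetime} of the ring. Rings are understood to be slightly prolonged beyond their lifetimes. A ring is a \emph{hub} if it comes from a post, and an \emph{edge} if it comes from a strip. An edge is \emph{adjacent} to the two hubs that it clasps, and conversely. A \emph{slice} is a ring taken at a single level.

An \emph{event} is an end $c$ of the lifetime of some ring, which is called the \emph{child} of the event. Choose for each event a \emph{parent}, that is, an adjacent ring for which the level $c$ is interior to the lifetime. For an edge, a parent exists by the second sentence of (b). For a hub, it exists by (a) and the first sentence of (b).

For each event, choose a compact interval of levels $J$ around $c$, interior to the lifetime of the parent. If these intervals are small enough, then:
\begin{enumerate}
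\item[(c)] The disks $\Delta\times t$, where $\Delta$ is the disk of the parent of an event and $t$ lies in the interval of this event, are pairwise distinct. Any two of them on the same leaf are more than $50\e$ apart.
\end{enumerate}
For distinct events, this holds by compactness, because the events lie on distinct leaves. For a single event, it holds because a ball of radius $100\e$ lies in a box. As a consequence, over $J$ and within distance $30\e$ of the parent, no lifetime ends except that of the child.

Call a slice of a hub \emph{quiet} if its level is interior to the lifetime, and does not belong to the interval of an event whose parent is this hub or is adjacent to it. A slice of a parent prevents at most two hubs from being quiet. So, (a) and (c) give:
\begin{enumerate}
\item[(d)] Every open ball of radius $\e$ meets a post at the level of a quiet slice.
\end{enumerate}

\subsection{Second step: inserting the handles.}\label{insert}
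For each ring, let $\hat I$ be the union of its lifetime with the intervals of its two ends. Surround the rings by disjoint thin boxes $\S^1\times\D^2\times\hat I$, the \emph{tubes}, with coordinates $(\theta,z,t)$.

\medbreak
\emph{Outside the tubes.} Consider an event $c$ with interval $J$. Let $N$ be a $3$-ball, a small neighborhood of the disk of the parent, which contains the solid torus $T$ of its tube and which meets the disks of no other rings than the adjacent ones. On $N\setminus{\rm Int}\,T$, take a closed $1$-form $\lambda$ vanishing near $\partial N$ and having period $1$ on the meridian of $T$. Choose a pulse $\xi$ at $c$ in $J$; its sign will be specified in section \ref{classes}. In $(N\setminus{\rm Int}\,T)\times J$, replace $\F$ by the foliation
$$dt=\xi(t)\lambda .$$
Do so for all events, and call the result $\F'$.

The period of $\lambda$ along each adjacent ring is $\pm1$. Adding an exact form supported near the tubes, we can make $\lambda=\pm d\theta$ near the adjacent tubes, and make $\lambda$ the angular form of $\D^2$ near $\partial T$. By (c), different events do not interfere. We use this normalized form to fill the tubes. Since the change \eqref{gauge} preserves the tubes, we can still use the original form to describe the leaves.

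\medbreak
\emph{Inside the tubes.} For each tube, choose a handle function $f$ whose critical values are the ends of the lifetime. Let $\SS$ be the foliation of $\S^1\times\hat I$ given by $dt=\xi(t)\lambda$ over the interval of each event whose parent is adjacent to the ring, and by $dt=0$ elsewhere. Pull it back by
$$(\theta,z,t)\longmapsto(\theta,f(z,t)).$$
The pullback is nonsingular. Indeed, $df$ vanishes only at the two critical values, and there the ring is a child, so that $\xi\ne0$ and $\lambda=\pm d\theta$. We modify this pullback over two kinds of intervals, on which $\SS$ is given by $dt=0$.

First, let $J$ be the interval of an event whose parent is the ring under consideration. Then $f^{-1}(J)\cong P\times J$. Since $\exp\xi$ is a commutator, the foliation $dt=\xi(t)\lambda$ near $\partial P\times J$ extends to a suspension foliation $\PP$ of $P\times J$, horizontal near $P\times\partial J$. On $\S^1\times f^{-1}(J)$ we use the pullback of $\PP$.

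Second, assume that the ring is a hub, and let $Q$ be a component of the set of its quiet levels. Choose a vector field $\zeta$ on $\overline Q$, positive inside and flat at the ends. Choose a closed $1$-form $\mu$ on $P$, vanishing near $\partial P$, with periods $1$ and $\sqrt2$. On $\S^1\times f^{-1}(Q)\cong\S^1\times P\times Q$ we use the foliation $df=\zeta(f)\mu$. We call this piece a \emph{whirl}. Every leaf of a whirl is dense in it.

These foliations of the tubes fit with $\F'$, and define a smooth foliation $\G$ of $M$.

\begin{lem}\label{minimal}
The foliation $\G$ is minimal.
\end{lem}
\begin{proof}
Each leaf of $\G$ restricted to a tube meets the lateral boundary of that tube. In $N\times J$ minus the tubes, each leaf covers the complement of the tubes in $N$, hence meets $\partial N\times J$. So, every leaf of $\G$ contains what remains of some leaf of $\F$ after removing the tubes and the balls $N$; this remainder is connected. By (d), every leaf of $\G$ enters a whirl.

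Therefore every leaf lies in the interior of its closure. The closure of a leaf, being a closed union of leaves, is then also open, and equals $M$.
\end{proof}

\subsection{Third step: the topology of the leaves.}\label{leaves}
We use the following criterion.

\begin{lem}\label{criterion}
Let $Y$ be a simply connected $3$-manifold without compact boundary component. Let $\Lambda$ be a locally finite union of at least two disjoint circles and proper lines in its interior. Assume that:
\begin{enumerate}
\item[(i)] Every embedded sphere and every properly embedded disk disjoint from $\Lambda$ cuts off from $Y$ a compact part disjoint from $\Lambda$;
\item[(ii)] No embedded sphere meets $\Lambda$ transversely in a single point.
\end{enumerate}
Then the exterior $X$ of $\Lambda$ in $Y$ is good.
\end{lem}
\begin{proof}
The compact parts in (i) are simply connected by van Kampen's theorem. The part cut off by a sphere has no other boundary, so it is contractible. By the sphere theorem \cite{Hem}, $\pi_2X=0$. Since $X$ has nonempty boundary, it is aspherical.

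The boundary components of $X$ are tori and open surfaces. If one of them is not $\pi_1$-injective, the loop theorem gives an embedded disk $D\subset X$ whose boundary is essential in $\partial X$. There are three cases.

If $\partial D\subset\partial Y$, the compact part given by (i) is simply connected, so its boundary consists of spheres. Hence $\partial D$ bounds a disk in $\partial Y$, a contradiction. If $\partial D$ lies on the annulus around a line, it is a meridian, contradicting (ii). If it lies on the torus around a circle, compressing this torus gives a sphere which separates the circle from the rest of $\Lambda$, contradicting (i).
\end{proof}

A slice of the parent of an event is \emph{active} if its level $t\in J$ satisfies $\xi(t)\neq0$; the ball $N\times t$ is then also called active. At the other levels, we put the solid torus $T\times t$ back into the leaves of $\F'$. With this convention, a leaf $Y$ of $\F'$ is made of pieces of two kinds, glued along spheres:
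\begin{itemize}
\item \emph{sheets}, which are leaves of $\F$ with the interiors of their active balls removed;
\item \emph{connectors}, which are copies of the infinite cyclic covering of $N\setminus{\rm Int}\,T$.
\end{itemize}
A connector is simply connected. Its boundary consists of a sequence of spheres and of one open annulus. These annuli make up $\partial Y$. The universal covering $\wt Y$ is a tree of connectors and of universal coverings of sheets.

The prolonged rings meet $Y$ along circles and lines. The lines come from the rings adjacent to an active slice. Each line runs successively through all the sheets attached to one connector. A line is \emph{transitional} if its levels cross an end of the lifetime; it then comes from the child of the event. No circle lies at an end of a lifetime, since $\xi(c)\neq0$. Let $\Lambda\subset Y$ be the union of the circles and lines whose levels are all interior to the lifetime of their ring.

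\begin{pro}\label{exterior}
The exterior $X$ of $\Lambda$ in $Y$ is good.
\end{pro}
\begin{proof}
We apply lemma \ref{criterion} to the preimage $\wt\Lambda\subset\wt Y$. Each component $C$ of $\wt\Lambda$ has a spanning surface $\Delta_C$, coming from the disk of its ring. For a circle, it is a disk. For a line, the disk is punctured once by the tube of the active parent. The punctured disk lies in a box together with $N$, so it lifts to an infinite band joining $C$ to the annulus of a connector.

In particular, each line stays at bounded distance from a component of $\partial\wt Y$. Hence its two ends are on the same side of any sphere. Since spheres separate $\wt Y$, condition (ii) follows.

Let now $S$ be a sphere or a proper disk disjoint from $\wt\Lambda$. Its two sides are simply connected.

\smallskip
\emph{Adjacent components lie on the same side.} Let $C,C'$ come from adjacent rings, their spanning surfaces meeting in a lift of the clasp. They are not both lines: by (c), both rings would be adjacent to the same parent, which is impossible for a hub and an edge. Say that $C$ is a circle. It crosses $\Delta_{C'}$ exactly once, so it is not null-homotopic in the complement of $C'\cup\partial\wt Y$. It is null-homotopic in its own side of $S$. So, this side contains $C'$.

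\smallskip
\emph{All quiet hubs lie on the same side.} Consider first a single sheet of $\wt Y$, regarded as a subset of the universal covering of a leaf of $\F$. In this covering, join two quiet hubs by a path, and mark points on it at steps of length at most $\e$. By (d), there is a quiet hub within $\e$ of each marked point. By (b), two successive ones are equal or joined by an edge. This holds in the covering too, because the short loops involved lie in boxes. Such an edge is a circle of $\wt\Lambda$, since both of its hubs are quiet. Thus the quiet hubs of one sheet lie on the same side.

Next consider a connector, belonging to an event $c$. If the parent is a hub, use (d) and (b) at level $c$ to choose an edge from it to a quiet hub, with $c$ interior to the lifetime of the edge. By (c), this configuration persists over all of $J$. The edge gives a line of $\wt\Lambda$ which is adjacent to a quiet hub in every sheet attached to the connector.

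If the parent is an edge, let $b$ be its hub other than the child. By (b), the level $c$ is interior to the lifetime of $b$. Choose in the same way an edge from $b$ to a quiet hub, persisting over $J$. Now $b$ gives a line of $\wt\Lambda$, which this edge joins to a quiet hub in every attached sheet. In both cases, all the attached sheets have their quiet hubs on the same side. The assertion follows.

\smallskip
\emph{The other side is compact and disjoint from $\wt\Lambda$.} By (c) and (d), every point of $\wt Y$ is at bounded distance from a quiet hub. So, the other side lies at bounded distance from $S$, and is compact. It therefore contains no line.

A circle coming from a hub is quiet, or else is joined to a quiet hub by an edge, by (d) and (b). This edge is neither active nor adjacent to an active slice, so it belongs to $\wt\Lambda$. Hence the compact side contains no hub.

Finally, consider a circle coming from an edge, and its hub given by the second sentence of (b). This hub is not active, since the edge gives a circle. It is not transitional either: otherwise the lifetime of the edge, which is interior to that of the hub, would end inside the interval of that event, contrary to (c). So, the hub belongs to $\wt\Lambda$, and the edge lies on the same side. This proves (i).
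\end{proof}

\begin{pro}\label{aspherical}
Every leaf of $\G$ is aspherical.
\end{pro}
\begin{proof}
The leaves of $\G$ restricted to a tube are of three types.

Those on which $f$ stays strictly between its critical values are coverings of $\S^1\times P$, hence good. They include the leaves of the whirls and of the pieces $\S^1\times P\times J$. They are attached along the boundary components of the exteriors $X$.

Those on which $f$ stays outside the lifetime are solid tori or solid cylinders. They restore what was there in $\F'$.

The others lie over the spirals of $\SS$ which cross a critical value $c$. If $O$ is the component of $\{\xi\neq0\}$ containing $c$, such a leaf is diffeomorphic to $f^{-1}(O)$. It replaces the solid cylinder $\D^2\times O$ around a transitional line. Relatively to the annulus $\partial\D^2\times O$, it has the homotopy type of this cylinder with one $1$-cell attached.

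Let $X^+$ be the result of these replacements in $X$. Up to homotopy relative to the boundary, it is $X$ with some $1$-cells attached. So it is good, by proposition \ref{exterior}. Every leaf of $\G$ is obtained by gluing manifolds $X^+$ and coverings of $\S^1\times P$ along boundary components.
\end{proof}

\section{Keeping the homotopy classes.}\label{classes}

By Thurston's part of theorem \ref{TM}, we can start from a foliation $\F$ in any given homotopy class of formal foliations. To prove theorem A, it remains to compare $\G$ with $\F$.

\subsection{As a $\Gamma_1$-structure.}
Consider an event. Near the ball $N$ and the adjacent tubes, let $\bar f$ be the function equal to the level outside the tubes, and to the handle functions inside. On the set $\{\bar f\in J\}$, define a map $u$ to $P$ as follows. On the tube of the parent, it is the projection $\S^1\times P\times J\to P$. Elsewhere, it is a primitive of $\lambda$ with values in $\R/\Z=\partial P$. Away from $N$ and the tubes, $u$ is a constant $*$. By construction, $\G$ is the pullback of $\PP$ by $(u,\bar f)$.

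The foliation $\PP$ agrees with the horizontal foliation on
$$(P\times\partial J)\cup(*\times J).$$
Up to homotopy, $P\times J$ is obtained from this subspace by attaching two $2$-cells. The classifying space of smooth co-oriented $\Gamma_1$-structures has trivial $\pi_2$ \cite{Mat,Th74}. So, $\PP$ is homotopic to the horizontal foliation relatively to this subspace. Pulling back the homotopy, we replace $\G$ on $\{\bar f\in J\}$ by the $\Gamma_1$-structure defined by $\bar f$.

After doing so for all events, the same argument removes the whirls, which are also pulled back from suspensions over $P$. What remains is $\F$ outside the tubes, and the $\Gamma_1$-structure defined by $f$ inside each tube. The linear homotopy from $f$ to the level leads back to $\F$.

\subsection{As a hyperplane field.}
In each tube, take a gradient-like vector field for $f$ on $\D^2\times\hat I$, vertical near the boundary. We can assume that the product structures $P\times J$ and $P\times Q$ of paragraph \ref{insert} were given by its orbits. After a positive rescaling, these fields extend by $V$ to a vector field $W$ on $M$. It is positively transverse to $\G$, except on the critical circles, where it vanishes.

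On a critical circle, $\G$ is defined by $\pm\xi(c)\,d\theta$. \emph{Choose the sign of each pulse so that $\partial/\partial\theta$ is positively transverse there.} This is possible because each event has only one child.

Let $\chi\ge0$ be supported in the interior of the tubes, and positive on the closure of $\{W\neq V\}$. For small $\eta>0$, the field $W+\eta\chi\,\partial/\partial\theta$ is positively transverse to $\G$. The fields
$$(1-s)W+sV+\eta\chi\,\partial/\partial\theta\qquad(0\le s\le1)$$
never vanish: where $\chi>0$ they have a nonzero $\theta$-component, and elsewhere they equal $V$. The last one is positively transverse to $\F$. So, the two hyperplane fields are homotopic, and theorem A is proved.

\section{Higher dimensions.}\label{higher}

We now prove theorem B. Pulling back a foliation through a torus bundle preserves minimality and the asphericity of the leaves. So, it is enough to treat a principal circle bundle $E\to B$.

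A $4$-ball is the union of $\S^1\times\D^3$ with a $2$-handle. Hence, as in \cite{Mei}, each extremum of the given Morse function can be traded for a Reeb component and a critical point of index $2$. We obtain on $B$ a foliation $\F$ with finitely many Morse singularities, all of index $2$.

Away from the singularities, we shall pull back to $E$ the construction of section \ref{making}. Above each singularity, we shall use holonomy along the fibre. Some leaves will then contain a whole $4$-dimensional neighborhood of the singular point, which is homotopically a cone on a torus. The following lemma allows them to be aspherical nevertheless.

\subsection{A link in the thickened torus.}
\begin{lem}\label{weave}
There is a link $\ell$ in the interior of $\T^2\times[1,2]$ with the following properties. Each component has nonzero degree on both circle factors. The exterior of $\ell$, with a cone attached along $\T^2\times1$, is aspherical, and all its other boundary tori are $\pi_1$-injective in this space.
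\end{lem}
\begin{proof}
Every knot in $\T^2\times[1,2]$ is homotopic to one whose exterior has a complete hyperbolic metric of finite volume in its interior \cite{My,Th82}. Take such a knot in the class $(1,1)$. Let $\ell$ be its preimage under the multiplication by $n$ in $\T^2$. Its components are again in the class $(1,1)$.

We cone off a cusp in the usual way (compare \cite{FM}). Write the cusp corresponding to $\T^2\times1$ as $(-\infty,3]\times\T^2$, with the metric $dr^2+e^{2r}g$ and $g$ flat. For $n$ large, $g$ has no closed geodesic shorter than $2\pi$. Choose a smooth convex function $h$ on $[0,3]$, equal to $r$ near $0$ and to $e^r$ for $r\ge2$. Replace the cusp by the cone with metric $dr^2+h(r)^2g$.

Away from the apex, the sectional curvatures lie between $-h''/h$ and $-(h'/h)^2$, so they are nonpositive. Near the apex, we have the Euclidean cone on a CAT(1) space, which is CAT(0) \cite[II.4.16, II.3.14]{BH}. The whole space is complete and locally CAT(0), hence aspherical. The other cusps are complete and locally convex in it, hence $\pi_1$-injective \cite[II.4.1, II.4.14]{BH}.
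\end{proof}

\subsection{The chain mail around the singularities.}\label{singmail}
Around each singularity, take a chart $\{|z|<10\}\subset\C^2$ in which $\F$ is defined by $t=|z_2|^2-|z_1|^2$. Take $V$ to be the gradient of $t$ there. Its flow preserves $\rho=|z_1||z_2|$ and the arguments $\theta_1,\theta_2\in\S^1$. Put
$$H=\{\rho\le3,\ |t|\le3\}\subset U=\{|z|<4\}.$$
For $t\ne0$, the level $H_t$ is a solid torus. Its longitudinal coordinate is $\theta_1$ if $t<0$, and $\theta_2$ if $t>0$. The part $1\le\rho\le3$ of $H$ is a box $\T^2\times[1,3]\times[-3,3]$. We write as if there were only one singularity.

Repeat paragraph \ref{mail} with the posts outside $U$, requiring (a) only for the balls centered outside $U$. This is possible because every point of $\partial U$ is a limit, in its leaf, of points outside $\overline U$. Take $\e$ so small that the balls of radius $100\e$ centered near $B\setminus U$ lie in boxes disjoint from $H$.

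For each $c\in\{-2,-1,1,2\}$, add a \emph{special ring} $m_c$, whose lifetime is a short interval around the level $c$. Its disk lies in the chart. It is a meridian disk of a solid torus slightly larger than $H_c$, with a narrow tongue which clasps a hub close to $\partial U$ and misses all other disks. The lifetime of $m_c$ is interior to that of this hub. The two ends of $m_c$ are events, whose parent is the hub. We also declare $c$ to be an event, with parent $m_c$, child $H$ and interval $J_c$.

After a small perturbation of the levels, which we do not record in the notation, all events lie on distinct leaves. Then (c) holds for small intervals; for the events $J_c$, one uses that $t$ is a first integral in the chart. Property (d) holds for the balls centered outside $U$. Paragraph \ref{insert} gives $\F'$, and a foliation $\G$ outside $H$. Over $J_c$, the form $\lambda$ has period $\pm1$ on the longitude of $H_t$.

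We describe the leaves as in paragraph \ref{leaves}, with the following conventions. At the levels where some $m_c$ is active, we treat $H$ as the tube of a ring of lifetime $[-2,2]$. Its core gives lines, which belong to $\Lambda$ if their levels lie in $(-2,2)$. At the other levels $t\in(-2,2)$, we remove the part $\rho<3$ of $H_t$ from the leaves. The sheets thus acquire boundary tori. These have no compact lifts to $\wt Y$, since a torus cannot be a boundary component of a simply connected $3$-manifold.

\begin{lem}\label{exterior2}
The exteriors $X$ are still good.
\end{lem}
\begin{proof}
Call \emph{special} the components of $\wt\Lambda$ which come from $H$ or from some $m_c$. Let $S$ be a sphere or a proper disk disjoint from the other components.

Before the active balls are removed, each level of $U$ is a solid torus, or a thickened torus if $H_t$ has been taken out. So, a path between two posts can be homotoped off $U$. Therefore the quiet hubs of one sheet of $\wt Y$ are still connected through ordinary edges. The argument for the connectors is unchanged; for an active $m_c$, the role of $b$ is played by its hub. Every point of $\wt Y$ is still at bounded distance from a quiet hub. The proof of proposition \ref{exterior} thus shows that $S$ has a compact side which contains no ordinary component.

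Suppose that $S$ also misses the special components. The compact side contains no line. A special circle covers some $m_c$. It crosses the spanning surface of a lift of its hub, always with the same sign, and this hub belongs to $\wt\Lambda$ as in the case of an edge. So the circle is not in the compact side, and condition (i) of lemma \ref{criterion} holds.

Condition (ii) holds for the ordinary lines as before. A sphere meeting $\wt\Lambda$ only at one point of a special line would have an end of this line on each side. This is impossible, since one side is compact.
\end{proof}

\subsection{Filling above the singularities.}
Trivialize $E$ over $H$ as $H\times\S^1$, with fibre coordinate $\varphi$. Its \emph{inner part} is $\{\rho\le2\}$. Its \emph{outer part} is $\{\rho\ge2\}=\T^2\times A\times[-3,3]$, where $A$ is the annulus with coordinates $(\rho,\varphi)$.

We modify $t$ into a function $\bar f$. In the inner part, place the link $\ell$ in $1<\rho<2$, and insert in a tube around each component a handle function with values $\pm2$, independently of $\varphi$. In the outer part, choose a disk $\D^2\subset{\rm Int}\,A$, and insert in $\D^2\times[-3,3]$ a handle function with values $\pm1$, independently of the factor $\T^2$. Between these two values, the levels of $\bar f$ in $A\times[-3,3]$ are copies of $A'$, the annulus with one handle.

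Choose a small interval $J_0$ around $0$, and a pulse at $0$ in it. Foliate $H\times\S^1$ as follows, $\xi$ denoting in each case the pulse of the interval.
\begin{itemize}
\item Over $J_c$, for $c=\pm1,\pm2$, use $d\bar f=\xi(\bar f)\lambda$. Here $\lambda$ is normalized by \eqref{gauge} to be $\pm d\theta_1$ or $\pm d\theta_2$ on the outer part, and to be a multiple of the longitudinal form on each tube of $\ell$. This multiple is nonzero, by lemma \ref{weave}.
\item Over $J_0$, use $d\bar f=\xi(\bar f)\,d\varphi$ on the inner part. On the outer part $\T^2\times A'\times J_0$, use the pullback of a suspension over $A'$ with monodromy $\exp\xi$ on the inner boundary circle and trivial monodromy on the outer one. It exists since $\exp\xi$ is a commutator.
\item Elsewhere, use $d\bar f=0$.
\end{itemize}
At each critical point of $\bar f$, the right-hand side of the equation is nonzero. So, we get a nonsingular foliation. It fits with the pullback of $\G$ to give a foliation of $E$.

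\begin{lem}\label{handle}
The leaves of $H\times\S^1$ on which $\bar f$ stays in $(-2,2)$ are good.
\end{lem}
\begin{proof}
It is enough to examine the leaves of the inner part and of the outer part separately.

A leaf of the outer part is a covering of $\T^2\times A$ or of $\T^2\times A'$, unless it lies over a spiral crossing $\pm1$. In that case, let $O$ be the corresponding component of $\{\xi\neq0\}$. The leaf is the product of a circle with the preimage of $O$ in $A\times[-3,3]$. Up to homotopy relative to its boundary, this preimage is $A\times O$ with a $1$-cell attached. All these leaves are good.

For $0<|t|<2$, consider the exterior of $\ell$ in the solid torus $H_t\cap\{\rho\le2\}$. Every component of $\ell$ has nonzero winding number. So, no component lies in a ball, and every boundary torus injects into the first homology of the exterior. The exterior is therefore good. Gluing in copies of $\S^1\times P$ around $\ell$ gives a good manifold $Z_t$.

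A leaf of the inner part is a covering of some $Z_t\times\S^1$, unless it lies over a spiral crossing $0$. In that case, it projects diffeomorphically onto $\{\rho\le2,\ \bar f\in O\}\subset H$, where $0\in O$. The subset $\{\rho\le1\}$ of this manifold is contractible, and the rest is a product with $O$. So, the leaf is homotopy equivalent to the coned-off exterior of lemma \ref{weave}, with copies of $\S^1\times P$ glued along the tori around $\ell$. Its boundary corresponds to $\T^2\times2$. By that lemma, it is good.
\end{proof}

The remaining leaves of $H\times\S^1$ are products with the fibre. They coincide topologically with those given by $\F'$, except over the spirals crossing $\pm2$. There, the solid cylinders around the lifts of $\ell$ are replaced exactly as for the transitional lines in proposition \ref{aspherical}. Up to homotopy, this only attaches $1$-cells to $X$, and we include these replacements in $X^+$.

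Every leaf of $E$ is thus obtained by gluing, along boundary components, circle bundles over the manifolds $X^+$, circle bundles over coverings of $\S^1\times P$, and the leaves of lemma \ref{handle}. By lemmas \ref{exterior2} and \ref{handle}, it is aspherical.

Finally, every leaf of $H\times\S^1$ meets $\{\rho=3\}$. So, as in lemma \ref{minimal}, every leaf of $E$ enters the preimage of a whirl, in which it is dense. The foliation is minimal, and theorem B is proved.

\end{document}
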